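\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Pr{{\mathbb P}}
\DeclareMathOperator{\E}{{\mathbb E}}
\DeclareMathOperator{\dist}{dist}
\def\Ac{{\mathcal A}}
\def\Bc{{\mathcal B}}
\def\Cc{{\mathcal C}}
\def\Ec{{\mathcal E}}
\def\Hc{{\mathcal H}}
\def\Ic{{\mathcal I}}
\def\Jc{{\mathcal J}}
\def\Sc{{\mathcal S}}
\def\e{\mathbf{e}_1}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A depinning transition for first-passage percolation with a columnar defect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study rotationally invariant first-passage percolation in $\R^d$, driven by a Poisson process, when travel is made faster inside a column. We show that for $d\ge4$ a sufficiently weak defect changes neither the time constant nor the limiting shape, and that the time it saves along the column has exponential tails, uniformly in the distance. Strong defects do change the time constant, so there is a phase transition at a strictly positive strength, as predicted in the physics literature. In every dimension we further show that the geodesic between two points at distance $n$ passes near their midpoint with probability at most $n^{-(d-1)/2+o(1)}$.
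\end{abstract}

\section{Introduction}

First-passage percolation models the spread of a fluid through a random medium. Suppose that the medium is made slightly faster along a single line. A minimizing path may stay close to the line and collect a small reward at a positive rate, or it may leave in search of fast regions in the bulk. Ahlberg, Damron and Sidoravicius~\cite{ADS} proved a shape theorem for this situation on $\Z^2$. They asked which such `columnar defects' change the limiting shape, and they pointed to the lack of a theory explaining when an arbitrarily weak defect can be detected.

Physicists predict that the answer depends on the dimension~\cite{TL,BK,HwN}: in the plane every favourable defect should be detectable, while for $d\ge3$ there should be a positive threshold. The first prediction was confirmed by Basu, Sidoravicius and Sly~\cite{BSS14} for two exactly solvable models of last-passage percolation; see~\cite{AY} for related work on directed polymers. Thresholds are known in other geometries, such as symmetrized last-passage percolation~\cite{BR}, randomized polynuclear growth~\cite{BSV} and polymers on trees~\cite{MY}. For a directed polymer in weak disorder, a threshold follows by comparison with the annealed model. First-passage percolation allows no such comparison, and as far as we know the second prediction has not been established for it in any dimension.

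In this paper we prove that there is a positive threshold in all dimensions $d\ge4$, for a family of undirected continuum models of the kind studied in~\cite{BSS26,AB}. We make no unproved assumptions on fluctuations or geodesics. The main task is to show that a geodesic returns to a line about as rarely as a random walk does, in a form that multiplies over any number of returns. To this end we shear the environment, which preserves its law, and count the shears for which the geodesic passes through prescribed places and beats the alternatives by a fixed margin. After a change of variables these shears are well separated, and a volume estimate bounds their density (Proposition~\ref{prop:pack}).

Several ingredients come from earlier work. Shear invariance is a familiar tool for continuum models~\cite{BCK,BD}, and it is used in~\cite{DEHP} to prove delocalization of minimal surfaces. The change of variables is that of Minty~\cite{Min} for monotone operators. We create the margin by a local modification in the spirit of van den Berg and Kesten~\cite{vdBK}, and we control backtracking with the straightness argument of Howard and Newman~\cite{HN}.

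Two problems are left open. The first is $d=3$, where our bound on returns just fails to be summable. The second is the lattice, which has no small shears. In particular, we do not settle the planar lattice question of~\cite{ADS}.

\subsection{Weak defects are invisible}

Let $d\ge2$ and $m=d-1$, and write points of $\R^d$ as $x=(t(x),u(x))\in\R\times\R^m$. Let $\omega$ be a Poisson process on $\R^d$ of any intensity $\nu>0$. Let $\psi:[0,\infty)\to(0,1]$ be strictly increasing on $[0,1]$, equal to $1$ on $[1,\infty)$, and such that $f(x):=\psi(|x|)$ is $C^2$ on $\R^d$. A \emph{path} is a Lipschitz curve, and passage times are given by
\[
\rho_\omega(x):=\psi\big(\dist(x,\omega)\big),\qquad T(\gamma):=\int_\gamma\rho_\omega\,ds,\qquad T(x,y):=\inf_{\gamma:x\to y}T(\gamma).
\]
Thus travel is faster near the Poisson points. We write $T_\omega$ when the configuration needs to be specified, and set $T_n=T_n(\omega):=T(0,n\e)$. The time constant is $\mu:=\lim_n\E T_n/n$, and the limiting shape is the Euclidean ball of radius $1/\mu$.

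Divide the column $\{|u|\le1\}$ into the \emph{cells} $\Cc_j:=[j,j+1)\times\{|u|\le1\}$, $j\in\Z$. Let $(\zeta_j)_{j\in\Z}$ be i.i.d.\ with values in $[0,1]$ and independent of $\omega$. The passage time $\bar T$ with a defect is obtained by replacing $\rho_\omega$ with $(1-\zeta_j)\rho_\omega$ on $\Cc_j$, for every $j$. By the Subadditive Ergodic Theorem, $\bar T(0,n\e)/n$ converges almost surely and in $L^1$ to a constant $\bar\mu\le\mu$.

\begin{thm}\label{thm:main}
Let $d\ge4$. There exists $\eps_0=\eps_0(d,\nu,\psi)>0$ such that if $\E\zeta_0\le\eps_0$, then $\bar\mu=\mu$ and
\[
\lim_{|x|\to\infty}\frac{\bar T(0,x)}{|x|}=\mu\quad\text{almost surely}.
\]
\end{thm}

Travelling along the axis shows that $\bar\mu\le1-\E\zeta_0$. So for the constant defect $\zeta_j\equiv\eps$ there is a critical value
\[
0<\eps_c\le1-\mu<1
\]
such that $\bar\mu=\mu$ for $\eps<\eps_c$ and $\bar\mu<\mu$ for $\eps>\eps_c$. Theorem~\ref{thm:main} is a consequence of the following stronger statement, which says that the total time saved by a weak defect is tight.

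\begin{thm}\label{thm:tight}
Let $d\ge4$. There exist $\eps_0,c>0$ and $C<\infty$ such that if $\E\zeta_0\le\eps_0$, then
\[
\Pr\big(T(0,n\e)-\bar T(0,n\e)>\lambda\big)\le Ce^{-c\lambda}\quad\text{for all }n\ge1\text{ and }\lambda\ge0.
\]
\end{thm}

\subsection{Returns of geodesics to the axis}

Applied with $\zeta_j\equiv\eps_0$, Theorem~\ref{thm:tight} shows that geodesics of the homogeneous model are transient for $d\ge4$: the length that a geodesic from $0$ to $n\e$ spends in the column has exponential tails, uniformly in $n$. The method also bounds the probability of a single return, in every dimension.

\begin{thm}\label{thm:mid}
Let $d\ge2$ and $0<\alpha<(d-1)/2$. There exists $C<\infty$ such that for all integers $0<j<n$,
\[
\Pr\big(\text{some geodesic for $T$ from $0$ to $n\e$ meets }\Cc_j\big)\le C\min\{j,n-j\}^{-\alpha}.
\]
\end{thm}

This gives a quantitative answer, for these models, to the midpoint problem of Benjamini, Kalai and Schramm~\cite{BKS}. On $\Z^2$ that problem was solved in~\cite{DH} under a differentiability assumption and in~\cite{AH} without it, and a polynomial rate was obtained in~\cite{DEP1} under a condition on the limiting shape. On $\Z^d$ the number of edges that are likely to lie on the geodesic is bounded in~\cite{DEP2}. The expected exponent is $(d-1)\xi$, where $\xi$ is the wandering exponent, and this is proved in~\cite{Ale} under unverified assumptions. Theorem~\ref{thm:mid} corresponds to the diffusive value $\xi=1/2$.

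\section{Preliminaries}

Constants $c,C\in(0,\infty)$ may change from line to line, and depend only on $d$, $\nu$ and $\psi$ unless otherwise indicated. Balls $B(x,r)$ are closed, and probability spaces are complete. Set $a:=\psi(0)$, so that $a\le\rho_\omega\le1$ and $\mu\ge a$. Geodesics exist by the Arzel\`a--Ascoli theorem, and comparison with a line segment shows, for every configuration, that
\begin{equation}\label{eq:length}
\text{an arc of a geodesic with endpoints $x,y$ has length at most $|x-y|/a$.}
\end{equation}
In particular, a geodesic spends length at most $r/a$ in any set of diameter $r$. Adding a point $q$ to $\omega$ lowers $\rho_\omega$ only in the open unit ball around $q$. It lowers $T_n$ by at most $2$, as we see by replacing the part of a path between its first and last visits to $B(q,1)$ with a segment.

We use the Vitali lemma in the following form. A finite family of balls has a disjoint subfamily such that every ball of the family meets a selected ball of at least the same radius, and is therefore contained in the concentric triple of that ball.

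The next estimate is standard (compare~\cite{HN} and~\cite[Lemma~2.1]{AB}), and we recall its proof in the appendix. Let
\[
\Delta(z,R):=\sup_{x,y\in B(z,R)}\big|T(x,y)-\mu|x-y|\big|.
\]

\begin{prop}\label{prop:conc}
For $R\ge1$, the variable $\Delta(z,R)$ is determined by $\omega\cap B(z,3R/a)$, and
\[
\Pr\big(\Delta(z,R)>s\big)\le Ce^{-cs^2/R}\quad\text{for all }s\ge R^{3/4}.
\]
\end{prop}

We also need to know that every long path can be made faster in many places. Given $\delta\in(0,1/100)$, partition $\R^d$ into a grid of half-open cubes of diameter $\delta$. A cube $Q$ is \emph{vacant} if $\dist(Q,\omega)>5\delta$. For integers $j$ and $R\ge8$, consider the sequences of cubes $Q_0,\dots,Q_{2R}$ in which $Q_0$ meets $\Cc_j$, consecutive cubes are at distance at most $15\delta$, and any two cubes are at distance at least $13\delta$. Let $\mathrm{Vac}(j,R)$ be the event that each such sequence contains at least $R$ vacant cubes. It is determined by $\omega\cap B(j\e,R)$.

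\begin{lma}\label{lem:vac}
We may fix $\delta$ so that $\Pr(\mathrm{Vac}(j,R)^c)\le Ce^{-R}$. On $\mathrm{Vac}(j,R)$, every path that meets $\Cc_j$ and is not contained in $B(j\e,R)$ passes through $R$ points of $B(j\e,R-1)$ that lie in vacant cubes and are at mutual distance at least $15\delta$.
\end{lma}

\begin{proof}
There are at most $C(\delta)C_d^{2R}$ sequences, where $C_d$ depends only on $d$. The cubes of a given sequence fail to be vacant independently, each with probability at most $C\delta^d$. The failure probability is therefore at most $C(\delta)C_d^{2R}2^{2R+1}(C\delta^d)^R$, which gives the bound for small $\delta$.

Take an arc of the path from a point $x_0\in\Cc_j$ to a point outside $B(j\e,R)$. Let $x_{i+1}$ be the last point of the arc at distance $15\delta$ from $x_i$. This defines $x_0,\dots,x_{2R}$, since these points remain in $B(j\e,2+30\delta R)\subset B(j\e,R-1)$. They are at mutual distance at least $15\delta$, and their cubes form one of the sequences above.
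\end{proof}

From now on $\delta$ is fixed, and we set
\[
g:=\tfrac12\delta\big(\psi(4\delta)-\psi(2\delta)\big)>0.
\]

\section{A packing bound for shears}

Fix $n\ge1$. A \emph{system} $\Ic$ is a finite family of disjoint closed intervals, of positive length and with integer endpoints, whose union contains $0$ and $n$. We write $\|\Ic\|$ for its total length. An interval of $\Ic$ is \emph{free} if it contains neither $0$ nor $n$. The \emph{gaps} of $\Ic$ are the bounded components of the complement of its union, and a gap is \emph{inner} if it lies in $(0,n)$. Let $G_*$ be the leftmost of the longest inner gaps, and set
\[
w(\Ic):=\prod_{G\ne G_*}|G|^{-1},
\]
where the product is over all gaps if none is inner. Define the \emph{gate} over $I\in\Ic$ and the region $V(\Ic)$ by
\[
K_I:=I\times\{|u|\le|I|\},\qquad V(\Ic):=\big\{(t,u):|u|\le|I|+\dist(t,I)\text{ for all }I\in\Ic\big\}.
\]
Let $A(\Ic)$ be the set of configurations with the following two properties.
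\begin{enumerate}[\quad a)]
\item Some geodesic from $0$ to $n\e$ is contained in $V(\Ic)$.
\item For every $i$, every path from $0$ to $n\e$ that avoids the gates over $i$ of the free intervals has passage time at least $T_n+gi$.
\end{enumerate}

\begin{prop}\label{prop:pack}
There exists $C\ge1$ such that for every $n$ and every system $\Ic$,
\[
\Pr\big(A(\Ic)\big)\le w(\Ic)^{m/2}\prod_{I\in\Ic}C|I|^{3m/2}.
\]
\end{prop}

\begin{proof}
Let $k$ be the number of free intervals. If $k=0$ then $w(\Ic)=1$, so we may assume that $k\ge1$. Let $v=(v_I)\in(\R^m)^k$ be indexed by the free intervals. Let $\phi_v:\R\to\R^m$ be the continuous function that equals $v_I$ on each free interval $I$, vanishes on the other intervals, is affine on each gap, and is constant on the two remaining half-lines. The shears
\[
S_v(t,u):=(t,u+\phi_v(t))
\]
preserve Lebesgue measure, fix $0$ and $n\e$, and satisfy $S_vS_{v'}=S_{v+v'}$. In particular, $S_v\omega$ has the law of $\omega$.

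For a gap $G$, set $L_G:=|G|+|I|$, where $I$ is the interval immediately to its left. Let $z_G(v)\in\R^m$ be $\sqrt{L_G}$ times the slope of $\phi_v$ on $G$. The linear map $v\mapsto z(v):=(z_G(v))_G$ is injective, and we denote its image by $\Hc$.

\begin{claim}\label{cl:taylor}
There is a constant $\kappa>0$ with the following property. If $\gamma\subset V(\Ic)$ is a geodesic for $\omega$ from $0$ to $n\e$, then there exists $p\in\Hc$ with $|p|\le C\sqrt n$ such that
\[
T_{S_v\omega}(S_v\gamma)\le T_n(\omega)+\langle p,z(v)\rangle+\kappa|z(v)|^2\quad\text{for all }v.
\]
\end{claim}

\begin{proof}
Parametrize $\gamma$ by arc length. Let $q(s)$ be a point of $\omega$ nearest to $\gamma(s)$, with ties broken lexicographically, and set $y(s):=\gamma(s)-q(s)$. Define
\[
\xi(s):=\big(0,\,\phi_v(t(\gamma(s)))-\phi_v(t(q(s)))\big)\mathbf 1_{\{|y(s)|<1\}},\qquad
\chi(s):=\big(0,\,\tfrac{d}{ds}\phi_v(t(\gamma(s)))\big).
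\]
Both are linear in $v$. The path $S_v\gamma$ has velocity $\dot\gamma+\chi$, and $\rho_{S_v\omega}(S_v\gamma(s))\le f(y+\xi)$; when $|y|\ge1$ this just says that $\rho\le1$. The first two derivatives of $f$ are bounded. Moreover $|\dot\gamma+\chi|\le1+\dot\gamma\cdot\chi+|\chi|^2/2$, and $|\dot\gamma+\chi|$ differs from $1$ by at most $|\chi|$. Hence, with no restriction on the size of $\xi$ and $\chi$,
\begin{equation}\label{eq:taylor}
f(y+\xi)\,|\dot\gamma+\chi|\le f(y)+\nabla f(y)\cdot\xi+f(y)\,\dot\gamma\cdot\chi+C\big(|\xi|^2+|\chi|^2\big).
\end{equation}
For almost every $s$, both $|\xi(s)|^2$ and $|\chi(s)|^2$ are at most
\[
\sum_G\frac{|z_G(v)|^2}{L_G}\,\mathbf 1_{\{\dist(t(\gamma(s)),G)\le1\}}.
\]
The part of $V(\Ic)$ where $\dist(t,G)\le1$ has diameter at most $5L_G$. So~\eqref{eq:length} gives $\int(|\xi|^2+|\chi|^2)\,ds\le10|z(v)|^2/a$. Now integrate~\eqref{eq:taylor}. The two middle terms give a linear functional of $z(v)\in\Hc$. Its norm is at most $C\sqrt n$ by the Cauchy--Schwarz inequality, since $\gamma$ has length at most $n/a$.
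\end{proof}

Let $\Lambda$ be the lattice of those $v$ with $v_I\in3|I|\Z^m$ for every free $I$. Fix $\omega$, and let
\[
\Sc:=\{v\in\Lambda:S_v\omega\in A(\Ic)\}.
\]
For $v\in\Sc$, choose a geodesic $\gamma_v\subset V(\Ic)$ for $S_v\omega$, let $p_v$ be the vector given by Claim~\ref{cl:taylor}, and define
\[
\Psi(v):=3\kappa z(v)-p_v\in\Hc.
\]

\begin{claim}\label{cl:sep}
If $v,v'\in\Sc$ are distinct, then $\|\Psi(v')-\Psi(v)\|_\infty\ge s_0:=2\sqrt{\kappa g/m}$.
\end{claim}

\begin{proof}
Let $J$ be the set of free intervals with $v_I\ne v'_I$, and write $z:=z(v'-v)$. The path $S_{v'-v}\gamma_v$ goes from $0$ to $n\e$. Over an interval $I\in J$ the path $\gamma_v$ satisfies $|u|\le|I|$, and the shear translates it by at least $3|I|$. So $S_{v'-v}\gamma_v$ avoids $K_I$. Property~b) for $S_{v'}\omega$ and Claim~\ref{cl:taylor} for $S_v\omega$ give
\[
T_n(S_{v'}\omega)+g|J|\le T_n(S_v\omega)+\langle p_v,z\rangle+\kappa|z|^2.
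\]
Add the same inequality with $v$ and $v'$ interchanged. With $Y:=\Psi(v')-\Psi(v)$ we obtain
\[
2g|J|\le\langle p_v-p_{v'},z\rangle+2\kappa|z|^2=\sum_G\big(Y_G\cdot z_G-\kappa|z_G|^2\big)\le\sum_{G:\,z_G\ne0}\frac{|Y_G|^2}{4\kappa}.
\]
A gap with $z_G\ne0$ is adjacent to an interval of $J$, so the last sum has at most $2|J|$ terms. Thus $|Y_G|^2\ge4\kappa g$ for some $G$.
\end{proof}

The open cubes of side $s_0$ centred at the points $\Psi(v)$, $v\in\Sc$, are therefore disjoint. By Vaaler's theorem~\cite{Vaa}, every section of a unit cube by a subspace through its centre has volume at least $1$. So each of our cubes meets $\Hc$ in a set of $mk$-dimensional volume at least $s_0^{mk}$.

The map $z$ acts on each of the $m$ coordinates by the same matrix $\mathsf M$, which has one row for each gap and $k$ columns. When $v\in[-N,N]^{mk}$, the section around $\Psi(v)$ lies within a distance of $3\kappa z([-N,N]^{mk})$ that is bounded in $N$ and $\omega$. Comparing volumes in $\Hc$ gives, as $N\to\infty$ and uniformly in $\omega$,
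\[
\big|\Sc\cap[-N,N]^{mk}\big|\le(1+o(1))\Big(\frac{6\kappa N}{s_0}\Big)^{mk}\det(\mathsf M^{\mathsf T}\mathsf M)^{m/2}.
\]
The expectation of the left side is $\Pr(A(\Ic))\,|\Lambda\cap[-N,N]^{mk}|$. Sending $N\to\infty$, we find that
\begin{equation}\label{eq:det}
\Pr\big(A(\Ic)\big)\le\det(\mathsf M^{\mathsf T}\mathsf M)^{m/2}\prod_{I\text{ free}}(C|I|)^m.
\end{equation}

If there is no inner gap, then $\mathsf M$ is square, and after reordering it is triangular with diagonal entries $\pm\sqrt{L_G}/|G|$. Otherwise $\mathsf M$ has $k+1$ rows. Deleting the row of an inner gap leaves a triangular matrix of the same kind. Deleting any other row leaves a singular matrix, because the intervals beyond that gap can be moved together. We have $L_G/|G|^2\le2|I|/|G|$, with $I$ the interval to the left of $G$. So in both cases the Cauchy--Binet formula gives
\[
\det(\mathsf M^{\mathsf T}\mathsf M)\le(k+1)\,w(\Ic)\prod_{I\in\Ic}2|I|.
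\]
Inserting this into~\eqref{eq:det}, and using $k+1\le2^k$, completes the proof.
\end{proof}

\begin{remark}
The vectors $p_v$ measure the response of the geodesic to a shear, and we have no useful estimate of their size. None is needed, since they move the points $\Psi(v)$ without changing their density.
\end{remark}

\section{From rewards to gates}

Given a set $\Ac\subset\Z$, let $N(\gamma)$ be the number of $j\in\Ac$ for which $\gamma$ meets $\Cc_j$. For $\lambda>0$, let $\mathrm{Gain}(n,\lambda)$ be the event that some path $\gamma$ from $0$ to $n\e$ satisfies
\begin{equation}\label{eq:gain}
T(\gamma)-6N(\gamma)\le T_n-\lambda.
\end{equation}
All three theorems will follow from the next proposition.

\begin{prop}\label{prop:red}
Let $d\ge2$ and $0<\alpha<m/2$. There exists $c_*>0$ such that for every sufficiently large power of two $R_0$ there are $\eps_0>0$ and $C_*<\infty$ with the following property. Suppose that either
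\begin{enumerate}[\quad i)]
\item $\Ac$ is independent of $\omega$ and contains each integer independently with probability $\eps\le\eps_0$; or
\item $\Ac=\{j_0\}$ is a deterministic singleton.
\end{enumerate}
Then for all $n\ge1$ and $\lambda>0$,
\begin{equation}\label{eq:red}
\Pr\big(\mathrm{Gain}(n,\lambda)\big)\le C_*e^{-n/10}+C_*\sum_{\Ic}e^{-2c_*\|\Ic\|}\,w(\Ic)^\alpha.
\end{equation}
The sum is over the systems with $\|\Ic\|\ge\lambda/2$ whose intervals all have length at least $R_0$. In case~ii) it is further restricted to systems in which every interval contains one of $0$, $j_0$ and $n$.
\end{prop}

The proof occupies the rest of this section. Starting from a path that satisfies~\eqref{eq:gain}, we add a few points to $\omega$ and obtain a configuration in $A(\Ic)$ for some system $\Ic$. We then show that a long system is exponentially unlikely, at a rate that exceeds the cost of the added points.

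We use three parameters, chosen in the order $\theta$, $R_0$, $\eps_0$. Here $1/\theta\ge2$ is a power of two, to be fixed at the end of the section. We take $R_0$ large depending on $\theta$, so that in particular $g\theta R_0\ge6$, and $\eps_0$ small depending on both. Constants do not depend on these parameters unless this is indicated. We also set $D:=\lceil240/a^2\rceil$.

\subsection{Adding points}

Call a power of two $R\ge R_0$ \emph{good for} $j\in\Z$ if $\mathrm{Vac}(j,R)$ occurs and
\[
6\,\big|\Ac\cap[j-4R,j+4R]\big|\le g\theta R.
\]
Let $R_j$ be the smallest good value. Set $E(j,R_0):=\{j\in\Ac\}$, and for larger powers of two let $E(j,R)$ be the event that $R/2$ is not good for $j$. The event $E(j,R)$ is determined by $\Ac$ and $\omega$ over the interval $[j-2R,j+2R]$, and $E(j,R_j)$ occurs for every $j\in\Ac$.

For $R>R_0$, Lemma~\ref{lem:vac} bounds the probability of $E(j,R)$ by $Ce^{-R/2}+2^{4R+1}\eps_0^{g\theta R/12}$, where the second term is absent in case~ii). For $R_0$ large and $\eps_0$ small we therefore have
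\begin{equation}\label{eq:E}
\Pr\big(E(j,R)\big)\le e^{-R/4}
\end{equation}
for all $j$ and $R\ge R_0$, with the single exception of $(j_0,R_0)$ in case~ii). Since $R_j\ge R>R_0$ implies $E(j,R)$, the event
\[
\Omega_n:=\big\{2R_j<\max\{n,|j|-1\}\text{ for all }j\in\Z\big\}
\]
satisfies $\Pr(\Omega_n^c)\le C(R_0)e^{-n/10}$.

For each grid cube $Q$ let $X_Q$ be a uniform point of $Q$, independent of everything else. For a finite set $\Sigma$ of cubes write $\omega^\Sigma:=\omega\cup\{X_Q:Q\in\Sigma\}$.

Suppose that $\Omega_n$ occurs and that $\gamma$ satisfies~\eqref{eq:gain}. Apply the Vitali lemma to the intervals $[j-2R_j,j+2R_j]$, for those $j\in\Ac$ whose cell is met by $\gamma$, and let $\Jc$ be the set of selected centres. Every $j$ in the original family is within $4R_{j'}$ of some $j'\in\Jc$, so
\[
6N(\gamma)\le g\theta\sum_{j\in\Jc}R_j.
\]
For $j\in\Jc$, the path $\gamma$ has diameter at least $\max\{n,|j|-1\}$, so it is not contained in $B(j\e,R_j)$. Keep $\theta R_j$ of the points provided by Lemma~\ref{lem:vac}. Let $\Sigma$ be the set of cubes containing the points kept, for all $j\in\Jc$. Then $6N(\gamma)\le g|\Sigma|$.

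The balls of radius $\delta$ around the points kept are disjoint, and $\gamma$ has length at least $\delta$ in each. On these balls $\rho_\omega\ge\psi(4\delta)$ and $\rho_{\omega^\Sigma}\le\psi(2\delta)$. The added points thus lower the passage time of $\gamma$ by at least $2g|\Sigma|$, and
\begin{equation}\label{eq:sigma}
T_n(\omega^\Sigma)+g|\Sigma|\le T_\omega(\gamma)-g|\Sigma|\le T_n(\omega)-\lambda.
\end{equation}

Now choose $\Sigma'\subset\Sigma$ to minimize $T_n(\omega^{\Sigma'})+g|\Sigma'|$. Write $\omega':=\omega^{\Sigma'}$, and call the points $X_Q$, $Q\in\Sigma'$, the \emph{pins}. One point lowers $T_n$ by at most $2$, so~\eqref{eq:sigma} gives $|\Sigma'|\ge\lambda/2$. Suppose that a path $\pi$ from $0$ to $n\e$ avoids the open unit balls around the pins indexed by $\Sigma''\subset\Sigma'$. Removing those pins does not change its passage time, so minimality gives
\begin{equation}\label{eq:margin}
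T_{\omega'}(\pi)\ge T_n\big(\omega^{\Sigma'\setminus\Sigma''}\big)\ge T_n(\omega')+g|\Sigma''|.
\end{equation}
Fix a geodesic $\Gamma$ for $\omega'$ from $0$ to $n\e$. By~\eqref{eq:margin}, it passes within distance $1$ of every pin.

\subsection{Construction of the system}

Let $\Jc'$ be the set of $j\in\Jc$ that contribute a pin. Let $\Bc$ consist of the pairs $(j,R_j)$ with $j\in\Jc'$, together with $(0,R_0)$ and $(n,R_0)$. We call the first entries of these pairs \emph{centres}, and define
\[
U:=\bigcup_{(j,R)\in\Bc}B(j\e,2R),\qquad Z_0:=\bigcup_{(j,R)\in\Bc}[j-DR,j+DR].
\]
The unit ball around a pin contributed by $j$ lies in $B(j\e,2R_j)$. So $\Gamma$ meets each of the balls that make up $U$, and $\rho_{\omega'}=\rho_\omega$ outside $U$.

Call a point $y=(t,u)\in\Gamma$ \emph{high} if $|u|\ge|t-j|$ for some centre $j$. Its \emph{shadow} is the smallest interval with integer endpoints containing $[t-|u|,t+|u|]$. Let $Z$ be the union of $Z_0$ and the shadows of all high points, and let $\Ic$ be the family of components of $Z$. This is a system. Each of its intervals contains a centre and has length at least $R_0$.

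\begin{claim}\label{cl:system}
We have $\omega'\in A(\Ic)$ and $\|\Ic\|\ge\lambda/2$. Moreover, $\Sigma'$ belongs to a family $\mathfrak S(\Ic)$ that depends only on $\Ic$ and $\theta$. This family has at most $\exp(C\theta\log(1/\theta)\|\Ic\|)$ members, each consisting of at most $\theta\|\Ic\|$ cubes.
\end{claim}

\begin{proof}
Let $(t,u)\in\Gamma$, let $I\in\Ic$, and let $j\in I$ be a centre. If $|u|<|t-j|$, then $|u|\le|I|+\dist(t,I)$. Otherwise the point is high and its shadow contains $j$. The shadow then lies in $I$, and $|u|\le|I|$. Thus $\Gamma\subset V(\Ic)$. A free interval $I$ contains some $j\in\Jc'$. Then $K_I$ contains $B(j\e,2R_j)$, and with it the unit ball around a pin. Property~b) now follows from~\eqref{eq:margin}.

For $j\in\Jc'\cap I$, the intervals $[j-2R_j,j+2R_j]$ are disjoint subsets of $I$. So there are $i\le\theta|I|$ pins over $I$, and summing over $I$ gives $\lambda/2\le|\Sigma'|\le\theta\|\Ic\|$. Each pin over $I$ is within distance $1$ of $\Gamma\cap K_I$, which by~\eqref{eq:length} lies in an arc of length at most $3|I|/a$. List the cubes of these pins in their order along that arc, preceded by a fixed cube meeting $K_I$. In grid units, the increments of this list are $i$ vectors in $\Z^d$ of total $\ell^1$-norm at most $C|I|$. The number of such lists is at most
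\[
\sum_{i\le\theta|I|}2^{di}\binom{\lceil C|I|\rceil+di}{di}\le\exp\big(C\theta\log(1/\theta)|I|\big).
\]
Multiplying over $I\in\Ic$ proves the claim.
\end{proof}

\subsection{Long systems are unlikely}

Call a high point \emph{exposed} if its shadow is not contained in $Z_0$. An exposed point forces a large deviation in the original configuration $\omega$. To state this, fix $\beta>0$ so small that
\[
\sqrt{24\beta/a}\,\sum_{i\ge0}2^{-i/8}<a/12.
\]
For integers $k$, $b\ge R_0$ and $i\ge0$, define
\[
F(k,b,i):=\big\{\Delta(k\e,11\cdot2^ib/a)>\beta2^{3i/4}b\big\},\qquad W(k,b,i):=B(k\e,D2^ib).
\]
By Proposition~\ref{prop:conc}, the event $F(k,b,i)$ is determined by $\omega\cap W(k,b,i)$. For $R_0$ large, the same proposition gives a constant $c_1>0$ such that
\begin{equation}\label{eq:F}
\Pr\big(F(k,b,i)\big)\le\exp\big(-c_12^{i/2}b\big).
\end{equation}
By an \emph{excursion} we mean the closure of a maximal arc of $\Gamma$ outside $U$. Both endpoints of an excursion lie in $U$. An excursion is a geodesic for $\omega$, because $\rho_{\omega'}\le\rho_\omega$ everywhere, with equality outside $U$.

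\begin{claim}\label{cl:exposed}
Let $y$ be exposed, and set $k:=\lfloor t(y)\rfloor$ and $b:=\lceil|u(y)|\rceil$. Then $b\ge R_0$, and $y$ lies on an excursion with an endpoint $x$ such that $|x-k\e|\le5b/a$. Moreover, there is an $i\ge0$ such that $F(k,b,i)$ occurs and this excursion contains an arc of length at least $2^ib/4$ inside $W(k,b,i)$.
\end{claim}

\begin{proof}
Write $h:=|u(y)|$. Since $y$ is exposed, $DR<|t(y)-j|+h$ for every $(j,R)\in\Bc$. If $q\in B(j\e,2R)$, then $|t(y)-j|\le|q-y|+2R$ and $|u(q)|\le2R$. Therefore
\begin{equation}\label{eq:thin}
|u(q)|\le\frac4D\big(|q-y|+h\big)\quad\text{for all }q\in U.
\end{equation}
In particular $y\notin U$. Since $y$ is high, some $(j,R)\in\Bc$ has $|t(y)-j|\le h$. For this pair $DR<2h$, so $h\ge R_0$, and $\Gamma$ meets $B(j\e,2R)$ within distance $3h$ of $y$. By~\eqref{eq:length}, the excursion through $y$ has an endpoint $x$ with $r:=|y-x|\le3h/a$. It follows that $|x-k\e|\le5b/a$. By~\eqref{eq:thin} we have $|u(x)|\le h/2$, and so
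\[
r\ge|u(y-x)|\ge h/2\ge b/4,\qquad\frac{|u(y-x)|}{|y-x|}\ge\frac a6.
\]
Let $x'$ be the other endpoint of the excursion. By~\eqref{eq:length}, $|x-y|+|y-x'|\le|x'-x|/a$, and hence $h\le2|x'-x|/a$. Applying~\eqref{eq:thin} to $x$ and $x'$ gives
\[
\frac{|u(x'-x)|}{|x'-x|}\le\frac{20}{aD}\le\frac a{12}.
\]
The unit vectors in the directions of $y-x$ and $x'-x$ are thus at distance at least $a/12$.

Follow the excursion from $y_0:=y$ towards $x'$, and let $y_i$ be the first point at distance $2^ir$ from $x$. Let $y_M$ be the last of these points that exists, and set $y_{M+1}:=x'$. Let $\hat y_i$ be the unit vector in the direction of $y_i-x$. For $0\le i\le M$, the points $x$, $y_i$ and $y_{i+1}$ belong to $B(k\e,11\cdot2^ib/a)$ and satisfy $T_\omega(x,y_i)+T_\omega(y_i,y_{i+1})=T_\omega(x,y_{i+1})$. If $F(k,b,i)$ fails, then
\[
\tfrac12|y_i-x|\,|\hat y_i-\hat y_{i+1}|^2\le|y_i-x|+|y_{i+1}-y_i|-|y_{i+1}-x|\le\frac{3\beta2^{3i/4}b}{\mu}.
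\]
Here the first inequality follows from $|y_{i+1}-y_i|\ge(y_{i+1}-y_i)\cdot\hat y_{i+1}$. Since $|y_i-x|\ge2^ib/4$, this gives $|\hat y_i-\hat y_{i+1}|^2\le24\beta2^{-i/4}/a$. By the choice of $\beta$, this cannot hold for all $i\le M$. So $F(k,b,i)$ occurs for some $i\le M$. The arc from $x$ to $y_i$ has length between $2^ib/4$ and $3\cdot2^ib/a^2$, and so it lies in $W(k,b,i)$.
\end{proof}

Set $c_2:=a/(4032D^2)$. Given a deterministic system $\Ic$ with union $Z$, let $\Ec(\Ic)$ be the event that at least one of the following holds.
\begin{enumerate}[\quad 1)]
\item There is a family of pairs $(j,R)$, possibly empty, such that the intervals $[j-2R,j+2R]$ are disjoint subsets of $Z$, every $E(j,R)$ occurs, and $\sum R\ge\|\Ic\|/(4D)-2R_0$.
\item There are an $i\ge0$ and a family of pairs $(k,b)$ with $b\ge R_0$ and $[k-b/2,k+b/2]\subset Z$, such that the balls $W(k,b,i)$ are disjoint, every $F(k,b,i)$ occurs, and $\sum b\ge c_22^{-i/4}\|\Ic\|$.
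\end{enumerate}

\begin{claim}\label{cl:long}
The event $\Ec(\Ic)$ occurs for the system constructed above. There is a constant $c_3>0$ such that, for $R_0$ large and $\eps_0$ small, every deterministic system satisfies
\[
\Pr\big(\Ec(\Ic)\big)\le C(R_0)\,e^{-c_3\|\Ic\|}.
\]
\end{claim}

\begin{proof}
If $|Z_0|\ge\|\Ic\|/2$, then 1) holds with the pairs $(j,R_j)$, $j\in\Jc'$. Suppose instead that $|Z_0|<\|\Ic\|/2$. The shadow of an exposed point lies in $[k-Db,k+Db]$, with $k$ and $b$ as in Claim~\ref{cl:exposed}, and only finitely many such intervals arise. The Vitali lemma gives exposed points $y^1,\dots,y^L$ for which these intervals are disjoint and
\[
6D\sum_lb_l\ge\|\Ic\|/2.
\]
The endpoints $x^l$ given by Claim~\ref{cl:exposed} lie over these disjoint intervals, so they are distinct. Each excursion is therefore used for at most two values of $l$.

Let $i_l$ be the index given by Claim~\ref{cl:exposed} for $y^l$. Since $\sum_i2^{-i/4}<7$, there is an $i$ such that
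\[
\sum_{l:\,i_l=i}b_l\ge\frac{2^{-i/4}\|\Ic\|}{84D}.
\]
Apply the Vitali lemma to the balls $W(k_l,b_l,i)$ with $i_l=i$, and let $\mathcal L$ index the selected balls. The arcs from Claim~\ref{cl:exposed} with $i_l=i$ lie in the triples of the selected balls, and they cover almost every point of $\Gamma$ at most twice. So~\eqref{eq:length} gives
\[
\sum_{l:\,i_l=i}\frac{2^ib_l}4\le2\sum_{l\in\mathcal L}\frac{6D2^ib_l}a.
\]
Hence $\sum_{l\in\mathcal L}b_l\ge c_22^{-i/4}\|\Ic\|$. Each interval $[k_l-b_l/2,k_l+b_l/2]$ lies in the shadow of $y^l$, so 2) holds.

Now fix a deterministic system. A family in 1) or 2) is determined by a collection of disjoint subintervals of $Z$, of length at least $R_0$ and with endpoints in $\frac12\Z$. Their endpoints form a set of at most $2\|\Ic\|/R_0$ points chosen among at most $3\|\Ic\|$. So there are at most $\exp(C\|\Ic\|R_0^{-1}\log R_0)$ families. The events in a given family are independent, and~\eqref{eq:E} and~\eqref{eq:F} give
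\[
\Pr\big(\Ec(\Ic)\big)\le e^{C\|\Ic\|R_0^{-1}\log R_0}\Big(e^{R_0}e^{-\|\Ic\|/(16D)}+\sum_{i\ge0}e^{-c_1c_22^{i/4}\|\Ic\|}\Big).
\]
The factor $e^{R_0}$ also accounts for the exceptional pair in case~ii). The bound follows for $R_0$ large.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:red}]
By Claims~\ref{cl:system} and~\ref{cl:long},
\begin{equation}\label{eq:union}
\Pr\big(\mathrm{Gain}(n,\lambda)\cap\Omega_n\big)\le\sum_{\Ic}\ \sum_{\Sigma'\in\mathfrak S(\Ic)}\Pr\big(\Ec(\Ic)\cap\{\omega^{\Sigma'}\in A(\Ic)\}\big),
\end{equation}
where $\Ic$ ranges over the systems described in the proposition. Choose $\eta\in(0,1)$ with $(1-\eta)^2m/2=\alpha$. For a deterministic $\Sigma'$, the law of $\omega^{\Sigma'}$ has density
\[
\prod_{Q\in\Sigma'}\frac{|\omega\cap Q|}{\E|\omega\cap Q|}
\]
with respect to the law of $\omega$. The factors are i.i.d.\ and have all moments. H\"older's inequality therefore gives $\Pr(\omega^{\Sigma'}\in A(\Ic))\le C_\eta^{|\Sigma'|}\,\Pr(A(\Ic))^{1-\eta}$, with $C_\eta\ge1$. A second application of H\"older's inequality, together with Proposition~\ref{prop:pack} and Claim~\ref{cl:long}, bounds each term of~\eqref{eq:union} by
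\[
\Pr\big(\Ec(\Ic)\big)^\eta\,C_\eta^{|\Sigma'|}\,\Pr\big(A(\Ic)\big)^{(1-\eta)^2}
\le C(R_0)\,e^{-\eta c_3\|\Ic\|}\,C_\eta^{\theta\|\Ic\|}\,w(\Ic)^\alpha\prod_{I\in\Ic}C|I|^{3m/2}.
\]
Set $c_*:=\eta c_3/4$, which does not depend on $\theta$, $R_0$ or $\eps_0$. By Claim~\ref{cl:system} we may fix $\theta$ so small that $|\mathfrak S(\Ic)|\,C_\eta^{\theta\|\Ic\|}\le e^{c_*\|\Ic\|}$. For $R_0$ large we also have $C|I|^{3m/2}\le e^{c_*|I|}$ whenever $|I|\ge R_0$. Adding the bound on $\Pr(\Omega_n^c)$ gives~\eqref{eq:red}.
\end{proof}

\section{Summing over returns -- Proofs of Theorems~\ref{thm:main}--\ref{thm:mid}}

\begin{proof}[\bf Proof of Theorem~\ref{thm:tight}]
Since $d\ge4$, we may apply case~i) of Proposition~\ref{prop:red} with $\alpha=5/4$. Take $R_0$ so large that
\begin{equation}\label{eq:half}
\sum_{L\ge R_0}e^{-c_*L}\ \sum_{\ell\ge1}\ell^{-5/4}\le\frac12.
\end{equation}
This is the only place where the assumption on the dimension is used.

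Give an interval $I$ the weight $e^{-c_*|I|}$, and a gap $G\ne G_*$ the weight $|G|^{-5/4}$. Cutting a system at $G_*$ leaves two chains of alternating intervals and gaps, one containing $0$ and the other containing $n$. If there is no inner gap, then there is a single chain. A chain containing a given integer consists of an interval containing that integer, continued on each side by any number of pairs made of a gap and an interval. By~\eqref{eq:half}, the total weight of all such chains is at most $4\sum_L(L+1)e^{-c_*L}<\infty$. Hence $\sum_\Ic e^{-c_*\|\Ic\|}w(\Ic)^{5/4}$ is bounded uniformly in $n$. Since $\|\Ic\|\ge\lambda/2$ in~\eqref{eq:red}, we conclude that
\begin{equation}\label{eq:tail}
\Pr\big(\mathrm{Gain}(n,\lambda)\big)\le Ce^{-c\lambda}\quad\text{for }0<\lambda\le n.
\end{equation}

We now compare the defect with a random set $\Ac$. Given $\omega$ and $(\zeta_j)$, place each $j$ in $\Ac$ independently with probability $\zeta_j$. Then $\Ac$ is as in case~i), with $\eps=\E\zeta_0$. Since $T_n\le n$, it suffices to consider $24\le\lambda\le n$. Suppose that $T_n-\bar T(0,n\e)>\lambda$, and let $\gamma$ be a path from $0$ to $n\e$ with $\bar T(\gamma)<T_n-\lambda$.

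Let $T^j(\gamma)$ be the part of $T(\gamma)$ accumulated in $\Cc_j$. We may assume that $T^j(\gamma)\le3$ for every $j$. Indeed, if $T^j(\gamma)>3$, choose two visits to $\Cc_j$ between which all but $1/2$ of this time is accumulated, and join them by a segment. The cell is convex and has diameter $\sqrt5<5/2$. So this operation does not increase $\bar T(\gamma)$ or the time in any other cell, and it makes $T^j(\gamma)<3$. Only finitely many cells need to be treated.

Let $\sigma$ be the sum of $\zeta_j$ over the cells met by $\gamma$. Then
\[
T_n\le T(\gamma)\le\bar T(\gamma)+3\sigma<T_n-\lambda+3\sigma,
\]
so that $\sigma\ge8$. Conditionally on $\omega$ and $(\zeta_j)$, the variable $N(\gamma)$ has mean $\sigma$ and variance at most $\sigma$. By Chebyshev's inequality, $N(\gamma)\ge\sigma/2$ with conditional probability at least $1/2$, and in that case~\eqref{eq:gain} holds. Therefore
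\[
\Pr\big(T_n-\bar T(0,n\e)>\lambda\big)\le2\,\Pr\big(\mathrm{Gain}(n,\lambda)\big),
\]
and~\eqref{eq:tail} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:tight}, translation invariance along the axis and Borel--Cantelli, there is an almost surely finite $M$ such that
\[
\bar T(0,j\e)\ge T(0,j\e)-M\log(2+|j|)\quad\text{for all }j\in\Z.
\]
Let $\gamma$ be a path from $0$ to $x$, and let $\Cc_j$ be the cell containing its last point in the column. Then
\[
\bar T(\gamma)\ge T(0,j\e)+T(j\e,x)-M\log(2+|j|)-4.
\]
If $|j|\le|x|^2$, then the right side is at least $T(0,x)-M\log(2+|x|^2)-4$. If $|j|>|x|^2$ and $|x|$ is large, then it is at least $a|j|/2\ge T(0,x)$. So almost surely
\[
0\le T(0,x)-\bar T(0,x)=O(\log|x|)\quad\text{as }|x|\to\infty.
\]
Finally, $T(0,x)/|x|\to\mu$ almost surely, by Proposition~\ref{prop:conc} and Borel--Cantelli.
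\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:mid}]
Apply case~ii) of Proposition~\ref{prop:red} with $\Ac=\{j\}$, and set $r:=\min\{j,n-j\}$. If a geodesic from $0$ to $n\e$ meets $\Cc_j$, then $\mathrm{Gain}(n,6)$ occurs. Every interval of a system in~\eqref{eq:red} contains one of $0$, $j$ and $n$, so $\sum_\Ic e^{-c_*\|\Ic\|}$ is bounded uniformly in $j$ and $n$. For each such system, either $\|\Ic\|\ge r/2$, or there are three intervals and both gaps have length at least $r/2$. In either case $e^{-c_*\|\Ic\|}w(\Ic)^\alpha\le C(\alpha)\,r^{-\alpha}$, and the theorem follows.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:conc}}

By~\eqref{eq:length}, passage times between points of $B(z,R)$ can be computed using paths inside $B(z,R+R/a)$. This proves the first statement.

For the second we use Talagrand's inequality~\cite[Theorem~4.1.1]{Tal}. For an event $B$ in a finite product space, it states that $\Pr(B)\,\Pr(d_B\ge s)\le e^{-s^2/4}$, where
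\[
d_B(\omega):=\sup_{b\ge0,\ \|b\|_2\le1}\ \inf_{\tilde\omega\in B}\ \sum_ib_i\mathbf 1_{\{\omega_i\ne\tilde\omega_i\}}.
\]
Let $r=|x-y|\ge1$, and take as coordinates the restrictions of $\omega$ to finitely many unit cubes that determine $T(x,y)$. By~\eqref{eq:length}, at most $Cr$ cubes lie within distance $1$ of a given geodesic. Changing $\omega$ in $i$ of these cubes, and arbitrarily in the cubes further away, raises the passage time of that path by at most $Ci$. So if $T_\omega(x,y)\le s'$ and $B=\{T(x,y)\ge s'+s\}$, then $d_B(\omega)\ge cs/\sqrt r$. Taking $s'$ or $s'+s$ to be a median gives Gaussian concentration around the median, and hence around the mean:
\begin{equation}\label{eq:gauss}
\Pr\big(|T(x,y)-\tau(r)|\ge s\big)\le Ce^{-cs^2/r},\qquad\text{where }\tau(r):=\E T(0,r\e).
\end{equation}
Here we have used rotational invariance.

Subadditivity gives $\tau(r)\ge\mu r$. For the opposite bound, note that a path from $0$ to $2r\e$ contains an arc from $0$ to the sphere of radius $r$ around $0$, followed later by an arc from the sphere of radius $r$ around $2r\e$ to $2r\e$. Apply~\eqref{eq:gauss} and a union bound over $1$-nets of these spheres. This gives $\tau(2r)\ge2\tau(r)-C\sqrt{r\log r}$ for $r\ge2$, and iterating yields
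\[
0\le\tau(r)-\mu r\le C\sqrt{r\log r}.
\]
Finally, apply~\eqref{eq:gauss} to the at most $CR^{2d}$ pairs of points in a $1$-net of $B(z,R)$, and use that $T$ is $1$-Lipschitz in each argument. Since $s\ge R^{3/4}$, both the error $C\sqrt{R\log R}$ and the polynomial factor are absorbed by changing $c$ and $C$. \qed

\end{document}
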